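\documentclass[runningheads]{llncs}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\CP}{\textsc{Clustered Planarity}}
\newcommand{\FCP}{\textsc{Flat Clustered Planarity}}
\newcommand{\SP}{\textsc{Synchronized Planarity}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}

\title{Clustered Planarity in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Cortese and Patrignani reduced \CP{} to its flat case in quadratic time. The
problem has since been shown to be polynomial, but the best known worst-case
bound is cubic in the number $n$ of vertices, and quadratic for flat instances.
We prove that \CP{} can be decided deterministically in $O(n\log^7 n+c)$ time,
where $c$ is the number of clusters, however deeply the clusters are nested. In
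particular, the reduction to the flat case can be carried out in near-linear
time. The same method decides \SP{} in $O(m\log^6 m)$ time on instances with $m$
edges. We discuss some consequences.
\end{abstract}

\section{Introduction}

A clustered graph (c-graph) consists of a planar graph and a hierarchy of vertex
sets, called clusters. It is c-planar if it has a planar drawing in which the
clusters are enclosed by pairwise disjoint simple closed curves, none of which
is crossed twice by the same edge. The problem of recognizing such graphs, \CP,
goes back to Lengauer~\cite{len} and to Feng, Cohen, and Eades~\cite{fce}. When
all clusters are connected it can be solved in linear time~\cite{cconn}.

Cortese and Patrignani~\cite{cp} proved that an arbitrary instance can be
transformed in quadratic time into a flat one, where no cluster other than the
root contains another. Their transformation subdivides an edge at the nested
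cluster boundaries that it crosses. The total number $d$ of crossings between
edges and boundaries can be $\Theta(n^2)$, and so can the size of their output.

The same parameter governs the algorithms found since. Fulek and
T\'oth~\cite{ft} placed the problem in P, with running time $O((n+d)^8)$.
Bl\"asius, Fink, and Rutter~\cite{bfr} solved the more general \SP{} problem in
$O(m^2)$ time, which gives $O((n+d)^2)$ for \CP. Fink and Rutter~\cite{fr}
lowered these bounds to $O(m\Delta)$ and $O(n+d\Delta)$, where $\Delta$ is the
largest degree of a pipe and the largest number of edges crossing one boundary,
respectively. To our knowledge these are the best bounds to date. In the worst
case $d\Delta$ is $\Theta(n^3)$, and it is $\Theta(n^2)$ for flat instances. We
remove the dependence on both $d$ and $\Delta$.

\begin{theorem}\label{th:main}
\CP{} can be decided deterministically in $O(n\log^7 n+c)$ time for c-graphs
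with $n$ vertices and $c$ clusters.
\end{theorem}

This brings the main theorem of~\cite{cp} within a polylogarithmic factor of the
optimum.

\begin{corollary}\label{co:flat}
An instance of \CP{} can be transformed in $O(n\log^7 n+c)$ time into an
equivalent instance of \textsc{Independent} \FCP{} of constant size.
\end{corollary}

The method is not tied to the tree structure of the clusters.

\begin{theorem}\label{th:sync}
\SP{} can be decided deterministically in $O(m\log^6 m)$ time for instances with
$m$ edges and no isolated vertices.
\end{theorem}

The algorithm does not list the edges that cross each boundary. It records only
how these sets change, as sequences of local rules on cyclic orders, and it
rewrites the sequences until every order has at most three elements. Two facts
make this fast. A whole series of rewritings can be performed in time governed
by the changes rather than by the sizes of the sets (Lemma~\ref{le:flatten}).
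Also, an entropy-like potential never increases, which keeps the representation
small (Lemma~\ref{le:cost}).

Several ingredients come from earlier work. The description of c-planarity by
cyclic orders on the boundaries is due to Bl\"asius and Rutter~\cite{br}. Our
rewriting step recasts the operations of~\cite{bfr}, whose treatment of
cut-vertices descends from~\cite{ft} and from Carmesin~\cite{car}. The test for
a pipe that closes on itself is also taken from~\cite{ft,bfr}. Akitaya, Fulek,
and T\'oth~\cite{aft} recognize weak embeddings in near-linear time by touching
only the light part of each pipe. The lists of Appendix~\ref{ap:flatten} are
modeled on PQ-trees~\cite{bl} with the meet levels of J\"unger, Leipert, and
Mutzel~\cite{jlm}, and they implement a path merge like that of mergeable
trees~\cite{merge}.

Section~\ref{se:prel} gives the definitions. Theorem~\ref{th:main} is proved in
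Section~\ref{se:main} and discussed in Section~\ref{se:rem}.
Sections~\ref{se:sync} and~\ref{se:rem2} do the same for Theorem~\ref{th:sync},
and Section~\ref{se:concl} lists open problems. The proofs of
Lemmas~\ref{le:cost} and~\ref{le:flatten} are given in full in the appendices.

\section{Preliminaries}\label{se:prel}

Logarithms are binary, $x_+=\max(x,0)$, and the model of computation is the word
RAM. A \emph{c-graph} $C(G,T)$ is a simple planar graph $G$ together with a
rooted tree $T$ whose leaves are the vertices of $G$. The internal nodes of $T$
are the \emph{clusters}, and we identify a node with the set of leaves below it.
For a node $\mu$, let $\delta(\mu)$ be the set of edges with exactly one end in
$\mu$. The c-graph is \emph{c-planar} if $G$ has a planar drawing with a closed
disc for each cluster, containing exactly its vertices, such that the disc
boundaries are disjoint and each edge meets each boundary at most once. It is
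\emph{flat} if all leaves have depth two, and \emph{independent} if no non-root
cluster contains an edge.

A \emph{rotation system} of a loopless multigraph gives a cyclic order of the
edges at each vertex. It is \emph{planar} if it comes from a planar drawing. Two
disjoint sets \emph{alternate} in a cyclic order if four elements appear
alternately from one and from the other.

\paragraph{Rules.}
A \emph{variable} is a finite non-empty set $X$ for which a cyclic order has to
be chosen. Its \emph{size} is $|X|$. A \emph{rule} ties a variable $X$, its
\emph{top}, to two or more variables, its \emph{ports}. There are two kinds.
\begin{itemize}
\item A \emph{partition rule} is given by a partition $X=S_1\cup\dots\cup S_p$
with $p\ge2$. Its ports are the \emph{parts} $S_i$. It requires that no two
parts alternate and that each part carries the induced order.
\item A \emph{split} is given by a partition $X=A\cup B$. Its ports $A+\beta$
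and $B+\alpha$ arise by contracting $B$, respectively $A$, to a new element. It
requires that $A$ is an interval and that the ports carry the contracted orders.
\end{itemize}
One port of each rule $\rho$ is its \emph{main port}, and the others are
\emph{side ports}. The rule \emph{removes} the elements of its top that are not
in its main port. Its \emph{loss} $\ell(\rho)$ is the size of the top minus that
of the main port, and $\ell^*(\rho)$ is the least loss over all choices of the
main port. For a split we always write $A+\beta$ for the main port. We assume
$|B|\ge2$, since otherwise the split is a mere renaming and is dropped. A split
is \emph{binary} if $|B|=2$. Every rule has $\ell(\rho)\ge1$ and removes at most
$\ell(\rho)+1$ elements.

\paragraph{Systems.}
A \emph{track} is a sequence $X_0,\rho_1,X_1,\dots,\rho_k,X_k$, with $k\ge0$, in
which $X_{i-1}$ and $X_i$ are the top and the main port of $\rho_i$ in some
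order. The rule is \emph{rising} if $X_i$ is its top and \emph{falling}
otherwise. A variable between a rising rule and a subsequent falling rule is a
\emph{peak}. The \emph{terminals} of a track are its two ends and the side ports
of its rules.

A \emph{system} is a set of disjoint tracks with two further kinds of
constraints. The terminals of size at least four are perfectly matched by
\emph{pipes}. A pipe has a bijection and a sign, and requires the bijection to
map one order to the other, or to its reverse, according to the sign. A terminal
of size three has two possible orders and is regarded as a Boolean unknown. The
system contains \emph{equations} $q=q'$ or $q=\neg q'$ among these and auxiliary
unknowns. To \emph{join} two terminals means to tie them by a pipe or, for size
three, by an equation. Rules are invariant under reversing all their orders, so
a track can be mirrored by changing the signs at its terminals. We do this
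silently when needed.

A \emph{wire} is a pipe between two track ends. The \emph{mass} of a system is
\[
 \sum_{\text{rules }\rho}\ell(\rho)\;+\;\tfrac12\sum_{\text{wires}}(\text{size
 of the wire}).
\]
An element persists through consecutive variables of a track. We store it once,
as a \emph{strand} with pointers to the rule or end where it begins and to the
one where it stops. Only terminals are stored as lists. A track with no rule and
size at most three is dropped, or replaced by an equation. The storage is then
linear in the mass, apart from the equations, which are only read at the very
end.

\paragraph{Unfolding a planar graph.}
The \emph{split components} of a pair $\{u,v\}$ in a block $\B$ are the edges
$uv$ and the components of $\B-\{u,v\}$, taken with their edges to $u$ and $v$.
The following is the standard description of planar embeddings by blocks and
SPQR-trees~\cite{ht,dt,gm}, in the form of embedding trees~\cite{spqo,bfr}. We
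have replaced each Q-node of an embedding tree by a path of nodes of degree
three.

\begin{lemma}\label{le:spqr}
Let $M$ be a loopless planar multigraph. In linear time one can compute a set of
equations and, for each block $\B$ and each vertex $v$ of degree at least three
in $\B$, a tree $\T(v,\B)$ whose leaves are the edges of $\B$ at $v$, with the
following properties.
\begin{enumerate}
\item For each $u$ such that $\{u,v\}$ has $k\ge3$ split components in $\B$, the
tree has one \emph{bond node} of degree $k$, whose branches correspond to these
components. All other internal nodes are \emph{rigid nodes} of degree three.
\item A rotation system of $M$ is planar if and only if no two blocks alternate
at a vertex and the rotations within the blocks are induced by cyclic orders at
the internal nodes of the trees such that the two bond nodes of each pair
$\{u,v\}$ have opposite orders and the rigid nodes satisfy the equations.
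\end{enumerate}
\end{lemma}

An \emph{unfolding} of $M$ expresses these conditions by rules. Regard each
vertex $v$ as the variable formed by its edges. If $v$ lies in several blocks,
make it the top of a partition rule whose parts are these blocks. Then cut the
internal edges of each tree, in any order. Each cut is a split, and the
variables left at the end are the internal nodes. Finally, join the two bond
nodes of each pair. If nodes are cut off one at a time, each tree becomes a
single track, and the unfolding has mass $O(|E(M)|)$.

Suppose that $M$ has an edge $\infty$ between two vertices $a$ and $b$, and let
$Y$ be the set of split components of $\{a,b\}$ in the block of $\infty$. In the
unfolding \emph{anchored} at $\infty$, the main ports below $a$ and $b$ are
those containing $\infty$. We root the two trees of this block at $\infty$ and
cut off their nodes one at a time, children before parents, until $Y$ is left.
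If $|Y|\ge3$ then $Y$ is the common bond node. If $|Y|\le2$ then all nodes are
cut off. In both cases we obtain a stretch of track that falls from $a$ to $Y$
and rises to $b$, and the side port of each of its splits is a single node.
Further edges between $a$ and $b$ only add strands running through the whole
stretch. Outside such a stretch, a rule whose top has size at most three imposes
nothing and is left out.

\section{Proof of Theorem~\ref{th:main}}\label{se:main}

Theorem~\ref{th:main} is the combination of the next two lemmas.

\begin{lemma}\label{le:encode}
Given a c-graph, in $O(n\log n+c)$ time one can either reject it or construct a
system, with mass and number of equations $O(n\log n)$, that is satisfiable if
and only if the c-graph is c-planar.
\end{lemma}

\begin{lemma}\label{le:solve}
The satisfiability of a system whose mass and number of equations are at most
$m$ can be decided in $O(m\log^6m)$ time.
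\end{lemma}

\begin{proof}[of Lemma~\ref{le:encode}]
Clusters with a single child can be suppressed in $O(n+c)$ time~\cite{cp}. The
\emph{skeleton} of a cluster $\mu$ is obtained from $G$ by contracting each
child of $\mu$ to a vertex, contracting the complement of $\mu$ to a vertex, and
deleting loops. The c-graph is c-planar if and only if the sets $\delta(\mu)$
can be cyclically ordered so that, in the skeleton of each cluster $\mu$, the
orders of the children and the reverse of the order of $\mu$ form a planar
rotation system~\cite{br}. Indeed, given a drawing, read the orders along the
boundaries and contract. Conversely, draw each skeleton on a sphere, remove
small discs around the vertices that stand for clusters or complements, and glue
along $T$. The result is again a sphere.

In each cluster choose a child with the most leaves and call it \emph{heavy}.
The other children are \emph{light}. In the skeleton of $\mu$, let $a$ be the
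heavy child and $b$ the complement. Each edge of the skeleton that does not
connect $a$ to $b$ is incident to a light child. An edge of $G$ lies in
$\delta(\nu)$ for $O(\log n)$ light nodes $\nu$. Hence these edges number
$O(n\log n)$ over all skeletons, and we list them by walking up the heavy paths
from the ends of each edge of $G$. The numbers of edges between $a$ and $b$ are
then computed bottom-up.

If a skeleton is not planar, reject. If it has no edge between $a$ and $b$, all
its edges are listed and we unfold it. Otherwise we use an anchored unfolding,
computed with just one of these edges. It gives a stretch from $\delta(a)$ to
$\delta(\mu)$ that touches listed edges only. We concatenate the stretches along
each heavy path, and join the two copies of every other non-empty set
$\delta(\nu)$. The order at a leaf of $T$ has no second constraint, so we close
it by a partition rule into singletons, which always holds. Time and mass are
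linear in $n$ plus the number of listed edges. \qed
\end{proof}

The rest of the section proves Lemma~\ref{le:solve}.

\subsection{Exchanging Two Rules}

Let $\rho$ and $\rho'$ be two rules with the same top $X$. Let $M(\rho,\rho')$
be the multigraph whose vertices are their ports. Each element of $X$ is an edge
between the two ports that contain it, and the two ports of a split are
connected by an \emph{inner edge} representing $\alpha$ and $\beta$.

\begin{lemma}\label{le:exchange}
Orders on the ports extend to an order on $X$ satisfying both rules if and only
if, after reversing those of $\rho'$, they form a planar rotation system of
$M(\rho,\rho')$.
\end{lemma}

\begin{proof}
The ports of a split determine the order on its top, which is the rotation
obtained by contracting the inner edge. Contraction does not affect whether a
rotation system is planar. So it suffices to consider two partitions of $X$,
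possibly with one part, and then $M$ is bipartite (compare~\cite{bfr}).

Given an order on $X$, place $X$ on the equator and draw the parts of each
partition as disjoint stars in one hemisphere. Conversely, take a planar
rotation system. Make $M$ connected by identifying vertices of the same side in
different components and concatenating their rotations. If one side still has
two vertices, some vertex of the other side has consecutive edges to distinct
neighbors, and we identify these neighbors across the common face. Eventually
each side is a single vertex, and the two rotations are opposite. This gives the
order on $X$. Each identification concatenates two rotations, so the parts do
not alternate and keep their orders. \qed
\end{proof}

An \emph{exchange} deletes $X$ and replaces the two rules by an unfolding of
$M(\rho,\rho')$, or rejects if this graph is not planar. It yields an equivalent
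system, and no new variable is larger than the largest port.

We mostly apply it at a peak $X$ between a rising rule $\rho$ and a falling rule
$\rho'$ whose main ports $a$ and $b$ have a common element $\infty\in X$. Such
an exchange is \emph{anchored} if it uses the unfolding anchored at $\infty$,
with the following convention.
\begin{quote}
(C) If a side port of one rule has a bond node for the main port of the other
rule, then the tree edges at this node are cut first.
\end{quote}
The peak is thereby replaced by falling rules followed by rising rules. An
element removed by both $\rho$ and $\rho'$ is \emph{shared}. If there is none,
the anchored exchange just \emph{swaps} the two rules.

\subsection{The Cost of a Rule}

Let $N\ge4$ bound the sizes of the initial variables, and hence of all later
ones. Put $L=\log N+2$ and $K=48L$. Let $f(x)=x\log x$, with $f(0)=0$, and
\[
 h(x_1,\dots,x_p)=f\Big(\sum_i x_i\Big)-\sum_i f(x_i).
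\]
We use three standard facts. The function $h$ is non-decreasing in each argument
and superadditive, being concave and homogeneous. It is at least
$\sum_i x_i-\max_i x_i$. Finally, $f(x')-f(x)\le L(x'-x)$ for integers
$0\le x\le x'\le N$.

The \emph{weight} $\wt(Y)$ of a variable is $|Y|-2$ if $|Y|\ge4$, and $0$
otherwise. For a partition rule with $p$ non-singleton parts let
$\varphi(\rho)=(p-1)_+$, and for a split let $\varphi(\rho)=0$. Define
\[
 \cost(\rho)=h(\text{weights of the ports of }\rho)+K\varphi(\rho),
\]
and let $\Psi$ be the total cost of the system. The cost does not depend on the
choice of the main port. The facts above give $\cost(\rho)=O(\ell(\rho)\log N)$,
and also
\begin{align}
 \ell^*(\rho)&\le\cost(\rho)
   &&\text{for splits with both ports of size}\ge4,\label{eq:split}\\
 \ell^*(\rho)\le h(|S_1|,\dots,|S_p|)&\le\cost(\rho)
   &&\text{for partitions without singletons.}\label{eq:part}
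\end{align}
In~\eqref{eq:split}, $\ell^*$ is the smaller of the two weights.
In~\eqref{eq:part}, replacing weights by sizes raises $h$ by at most
$3pL\le K(p-1)$.

\begin{lemma}\label{le:cost}
An anchored exchange does not increase $\Psi$.
\end{lemma}

The proof is in Appendix~\ref{ap:cost}. It rests on the fact that conditioning
does not increase entropy. The term $K\varphi$ pays for the rounding errors.

\subsection{Flattening a Hill}

A \emph{hill} is a stretch of a track that consists of rising rules followed by
falling rules, and has a strand $\infty$ running through all its variables. To
\emph{flatten} it means to apply the anchored exchange at its first peak until
no peak is left. The \emph{charge} of a split is $|B|-2$. The charge of a
partition rule whose non-singleton side parts have sizes $s_1,\dots,s_q$ is
$\sum_i s_i+h(s_1,\dots,s_q)$. Binary splits and singleton parts thus carry no
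charge.

\begin{lemma}\label{le:flatten}
A hill of total loss $\ell$ and total charge $\chi$ can be flattened, or the
system rejected, in $O(\ell\log(\ell+2)+\chi)$ time. The process can be stopped
after any exchange that creates a part. Moreover:
\begin{enumerate}
\item\label{fl:mass} The total losses of the rising rules and of the falling
rules of the stretch do not increase, and the mass of the system grows by
$O(\chi)$.
\item\label{fl:on} A new partition rule on the stretch replaces a single
partition rule of at least the same loss. The side port of a new split on the
stretch has size three or is no larger than an old side port.
\item\label{fl:off} A variable created off the stretch is no larger than an old
or new side port. The top of a partition rule created off the stretch is an old
side port.
\item\label{fl:again} If the resulting rules are repeatedly rearranged into
hills, with their side ports unchanged, and flattened again, then the terms
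$O(\chi)$ in time and mass are incurred only once.
\end{enumerate}
\end{lemma}

Here ``old'' and ``new'' refer to one exchange. The proof is in
Appendix~\ref{ap:flatten}. Note that the bounds do not depend on the sizes of
the variables along the hill.

\subsection{The Algorithm}

Let $D>20$ bound the sizes of all variables, and call a variable \emph{big} if
its size exceeds $0.95D$. A \emph{phase} eliminates the big variables by a
sequence of \emph{rounds}. Then $D$ is replaced by $\lfloor0.95D\rfloor$.

We will need to change the main port of a rule from $Y$ to $Z$. To do so, cut
the track at $Y$, join the end that is cut off to the side port $Y$, and let the
track of the rule end at $Z$, which keeps its pipe. The loss changes by
$|Y|-|Z|$, and at most one wire appears, of size $|Z|$. So the mass grows by at
most $|Y|-|Z|/2$. One scan of a track, keeping the list of current strands,
performs all such changes in time linear in its storage plus the sizes $|Y|$.

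\paragraph{Normalization.}
A round begins with three steps.
\begin{enumerate}
\item If the main port of a partition rule is a singleton and a larger part
exists, make that part the main port. Then remove each singleton side part by a
separate partition rule of loss one, placed before the remaining parts are
separated.
\item In each rule with a big top and $\ell^*\le D/4$, make the largest port the
main port. Drop the splits that become renamings.
\item Concatenate distinct tracks along big wires. If a big wire joins the two
ends of one track, regard the track as a cycle and move the wire to a smallest
variable of the cycle.
\end{enumerate}
In steps 1 and 2 the new main port is at least twice as large as the old one. In
step 2 this holds because $0.7D\ge2(D/4+2)$. Hence normalization does not
increase the mass. It leaves $\Psi$ unchanged and takes linear time. Afterwards
no side port is big.

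A cycle without rules asks for a cyclic order that a given permutation $\pi$
preserves, or reverses. The former exists if and only if all cycles of $\pi$
have equal length. The latter exists if and only if $\pi$ is an involution with
at most two fixed points. We test this, and then delete the track or reject.

A \emph{corridor} is a maximal sequence of consecutive big variables, together
with the rules that have them as tops. It is either a whole cycle, or it begins
and ends with \emph{end rules}, whose main ports are not big. Each corridor
contains a peak, namely any of its largest variables. A rule with a big top is
\emph{large} if $\ell^*>D/4$. Large rules are end rules. If there is no
corridor, the phase is over.

\paragraph{Choosing the hills.}
In each corridor choose at least a third of the peaks, no two of them
consecutive. For a chosen peak $X$, let $H$ be the maximal sequence of rising
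rules before $X$ and of falling rules after $X$ within the corridor. These
stretches have no rule in common. None has a wire in its interior, since the
wire of a cycle lies at a smallest variable.

On either side of $X$, the rules of $H$ with a big main port have total loss
less than $D/20$, so they remove fewer than $D/10$ elements of $X$. An end rule
that is not large removes at most $D/4+1$. Since $2(D/10+D/4+1)<0.95D$, some
element $\infty$ of $X$ is removed by none of these rules. In each large rule of
$H$ we make the port containing $\infty$ the main port. Now $H$ is a hill.

We flatten $H$, but stop as soon as an exchange creates a big side port. In that
case we say that $H$ \emph{fails}.

A cyclic corridor with a single peak needs more work, because flattening turns
the variable at its wire into a new peak. We carry the rising rules across the
wire to the front of the track, last rule first, in time proportional to their
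loss. This moves the wire to the smallest variable and forms a new hill. We
repeat flattening and carrying until the peak is not big or no rule is left. The
loss on each side stays below $D/20$, so every pass has a strand $\infty$ and no
pass fails. Each pass lowers the peak by the loss of one side. Hence the losses
of all passes add up to $O(D)$.

\begin{lemma}\label{le:round}
A round applied to a system of mass $W$ takes $O(W\log W)$ time, does not
increase $\Psi$, and increases the mass by $O(\Psi)$.
\end{lemma}

\begin{proof}
The claim on $\Psi$ is Lemma~\ref{le:cost}. Consider a rule of a chosen hill. If
it is not large, its main port is a largest port. It is then a binary split or
the removal of a singleton, and has charge zero, or it has charge
$O(\cost(\rho))$ by~\eqref{eq:split} and~\eqref{eq:part}. If it is large, then
$D<4\ell^*(\rho)\le4\cost(\rho)$. So both its charge and the mass added by
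changing its main port are $O(\cost(\rho))$. The bound on the mass now follows
from Lemma~\ref{le:flatten}.

For the time, a large rule already had loss above $D/4$, so the chosen hills
have total loss $O(W)$ and total charge $O(W\log W)$. The passes over a cycle
have total loss $O(D)$, which is proportional to the mass of its big wire. Apply
Lemma~\ref{le:flatten}. \qed
\end{proof}

\begin{lemma}\label{le:phase}
If the mass stays below $W$, a phase has $O(\log W)$ rounds.
\end{lemma}

\begin{proof}
Fix a corridor of the first round, and call its \emph{family} the corridors that
arise from it. Different families never merge, because the side ports through
which hills are attached to the rest of the system are not big.

If a hill does not fail, then by Lemma~\ref{le:flatten}(\ref{fl:off}) it creates
no big variable off the stretch. Its peak disappears. A big end of the hill
remains the main port of a rule belonging to an unchosen peak, so it does not
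become a peak. A cycle with a single peak loses its big peak too. Normalization
creates no peak. Thus a round in which the family has no failure removes a third
of its peaks.

It remains to show that a family has at most two failures. Call a large
partition rule \emph{wide}. The family starts with at most two wide rules. The
other partition rules of a hill have loss at most $D/4$. By
Lemma~\ref{le:flatten}(\ref{fl:on}) and~(\ref{fl:off}), the number of wide rules
therefore cannot grow by flattening, and it does not grow by normalization. At a
failure, the big side port is a part of a partition rule on the stretch, by
Lemma~\ref{le:flatten}(\ref{fl:on}). This rule has loss above $D/4$, so it
descends from a wide rule. But it has a big part, so it is not wide itself.
Hence every failure lowers the number of wide rules. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{le:solve}]
Initially $N=O(m)$ and $\Psi=O(m\log m)$. There are $O(\log m)$ phases. By
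Lemma~\ref{le:round}, the mass after $r$ rounds is $O((r+1)m\log m)$. By
Lemma~\ref{le:phase} and induction on the phases, each phase has $O(\log m)$
rounds. So there are $O(\log^2m)$ rounds, the mass stays $O(m\log^3m)$, and the
phases take $O(m\log^6m)$ time in total.

Now all variables have size at most $20$, and we store them explicitly. For
$D=20,19,\dots,4$ we proceed as follows. Drop every split that has a port as
large as its top, since it is only a renaming. Identify variables along pipes,
and test the cycles without rules as above. Every remaining variable of size $D$
is then the top of two rules. Exchange these rules, with an arbitrary unfolding.
This takes constant time per variable and creates only smaller variables. Each
of these steps multiplies the size of the system by a constant.

In the end all variables have size at most three. A partition rule on such a top
always holds, and a split is at most an equation. What remains is a set of
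equations $q=q'$ and $q=\neg q'$, no more numerous than the steps performed so
far. A graph search decides it in linear time. \qed
\end{proof}

\section{Remarks about Theorem~\ref{th:main}}\label{se:rem}

To prove Corollary~\ref{co:flat}, decide the instance and output one of two
fixed independent flat c-graphs. A single vertex serves as the positive one. For
the negative one take a $6$-cycle with opposite vertices in the same cluster. In
a c-planar drawing we could connect the two vertices of each cluster without
crossings, and this would draw $K_{3,3}$.

This transformation works by solving the instance. Unlike the one of~\cite{cp},
it does not return a subdivision of the input graph.

The algorithm also handles prescribed rotations. To fix the order at a vertex up
to reversal, take a caterpillar with internal nodes of degree three whose leaves
appear in that order. Cut it into binary splits, and tie all its nodes to one
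Boolean unknown. We use this \emph{rigid gadget} in place of the partition into
singletons in Lemma~\ref{le:encode}, with the same unknown for all vertices.
Since drawings can be mirrored, we obtain the following.

\begin{corollary}
In $O(n\log^7n+c)$ time one can decide whether a c-graph has a c-planar drawing
with prescribed rotations at any given set of vertices.
\end{corollary}

\section{Proof of Theorem~\ref{th:sync}}\label{se:sync}

An instance of \SP~\cite{bfr} is a loopless multigraph whose vertices are
divided into P-vertices and Q-vertices. Some disjoint pairs of P-vertices are
matched by bijections between their edges. The Q-vertices have reference
rotations and are partitioned into cells. The question is whether there is a
planar rotation system in which matched vertices have opposite rotations and,
within each cell, either all vertices have their reference rotation or all have
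its reverse.

Reject if the graph is not planar, and otherwise unfold it. Join the matched
vertices. Close each unmatched P-vertex by a partition rule into singletons.
Close each Q-vertex by a rigid gadget, with one Boolean unknown per cell. By
Lemma~\ref{le:spqr} this takes linear time and yields an equivalent system with
mass and number of equations $O(m)$. Lemma~\ref{le:solve} completes the proof.
\qed

\section{Remarks about Theorem~\ref{th:sync}}\label{se:rem2}

Bl\"asius, Fink, and Rutter~\cite{bfr} give linear-time reductions to \SP{} from
\textsc{Atomic Embeddability}, from \textsc{Partially PQ-Constrained Planarity},
and from \textsc{SEFE} for two graphs with a connected shared graph. All these
problems can therefore be decided in $O(m\log^6m)$ time on inputs of size $m$.

In a flat c-graph the skeletons have total size $O(n)$. Hence the system of
Lemma~\ref{le:encode} has mass $O(n)$, and \FCP{} can be decided in
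$O(n\log^6n)$ time.

\section{Conclusions and Open Problems}\label{se:concl}

We showed that \CP{} and \SP{} can be decided in near-linear time. Up to
polylogarithmic factors, neither the depth of the hierarchy nor the number of
edges on a boundary affects the complexity. We did not reach linear time, and
our theorems concern the decision problems only. The following questions remain.

\begin{itemize}
\item Can \CP{} be decided, or at least reduced to \FCP, in linear time?
\item Can a compact description of a c-planar drawing be computed in near-linear
time? This would require undoing the exchanges without listing the orders on all
boundaries.
\item A recent preprint gives a polynomial-time algorithm for \textsc{SEFE} with
two graphs and an arbitrary shared graph~\cite{sefe}. Can that problem be solved
in near-linear time as well?
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{le:cost}}\label{ap:cost}

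Let $M=M(\rho,\rho')$ be planar. For a port $u$, let $E_u$ be the sum of the
$h$-terms in the costs of the new rules below $u$.

We will use a non-negative table $(t_{uv})$, with rows indexed by the ports of
$\rho$ and columns by those of $\rho'$, such that the entries in the row or
column of each port $u$ sum to at most $\wt(u)$. Write $t_u$ for that row or
column. By superadditivity and monotonicity of $h$, the sum of $h(t_u)$ over the
rows is at most the $h$-term of $\rho'$, and the sum over the columns is at most
the $h$-term of $\rho$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
 \sum_u\big(E_u-h(t_u)\big)\le K\cdot(\text{decrease of the total }\varphi).
\end{equation}

Let $n_{uv}$ be the number of edges between $u$ and $v$. Except in Case~1, we
let $t_{uv}$ be the weight of the bond node of $\{u,v\}$, or $0$ if there is
none. This table is admissible, because the values $\deg-2$ of the internal
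nodes of $\T(u,\B)$ sum to $\deg_\B(u)-2$.

\paragraph{Case 1: two splits, and all four numbers $n_{uv}$ are positive.}
Then $M$ is $K_4$ with parallel edges, and $\varphi$ remains zero. Index the
main ports by $0$ and the side ports by $1$. Put $r_{uv}=n_{uv}$ if $u=v$, and
$r_{uv}=n_{uv}-1$ otherwise. The row or column of each port $u$ in the table
$(r_{uv})$ sums to $|u|-2$. Let $t_{uv}=r_{uv}$ if $r_{uv}\ge2$, and $t_{uv}=0$
otherwise. This table is admissible.

The tree of each port has one rigid node and at most two bond nodes. A split
with the rigid node as a port costs nothing. At $a$, anchoring makes us cut off
the bond node for the side port of $\rho'$ first, if it exists. This gives ports
of sizes $n_{01}+1=r_{01}+2$ and $n_{00}+2=r_{00}+2$. At the side port of
$\rho$, convention (C) makes us cut at the bond node for $b$ first, if it
exists. This gives sizes $n_{10}+1=r_{10}+2$ and $n_{11}+2=r_{11}+2$. All other
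splits have the rigid node as a port. The ports of $\rho'$ are symmetric. Hence
$E_u\le h(t_u)$ for all $u$.

\paragraph{Case 2: two splits, and some $n_{uv}$ is zero.}
Then $M$ is a $4$-cycle, possibly with one chord, with parallel edges. It has no
cut-vertex. The tree of a port $u$ has at most two internal nodes, and they are
bond nodes for ports of the other rule. So at most one split below $u$ has
positive cost, and $E_u\le h(t_u)$.

\paragraph{Case 3: at least one rule is a partition rule.}
Call a block $\B$ of $M$ \emph{exceptional} if its number $V_\B$ of vertices is
at least four. We first show that
\begin{equation}\label{eq:phi}
 \text{the total $\varphi$ decreases by at least }
 \tfrac14\sum_{\B\text{ exceptional}}V_\B .
\end{equation}
The non-singleton parts of the new rules come from the blocks that are not
bridges.

Suppose that both rules are partition rules. If all blocks are bridges, the new
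$\varphi$ is zero. Otherwise let the $r$ other blocks span $V$ vertices and form
$k\ge1$ connected components, so that $V=k+\sum_\B(V_\B-1)$. The old $\varphi$
is at least $V-2$, and the new one is $\sum_\B V_\B-V=r-k$. The decrease is at
least $\sum_\B(V_\B-2)$, which gives~\eqref{eq:phi}.

Suppose that one rule is a split. Let the other have $p$ non-singleton parts, of
which $k$ are adjacent to both ports of the split. These $k$ parts and the two
ports form one block. Every other part forms a block with one of the two ports.
The new $\varphi$ is $p-k$ if $k\ge1$, and at most $(p-1)_+$ if $k=0$. There is
an exceptional block only if $k\ge2$, and then the decrease is
$k-1\ge(k+2)/4$. This proves~\eqref{eq:phi}.

We now bound $E_u$. A block with three vertices consists of the two ports of a
split and one part. This part $u$ lies in no other block, and $E_u\le h(t_u)$ as
in Case~2.

Let $u$ be any other port, and let $w_\B$ be the weight of the set of edges of
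$\B$ at $u$. The partition rule below $u$ contributes
$f(\sum_\B w_\B)-\sum_\B f(w_\B)$. If $\B$ is not exceptional, the tree
$\T(u,\B)$ has at most one internal node. Then its splits cost nothing, at most
one $t_{uv}$ with $v\in\B$ is non-zero, and $w_\B=\sum_{v\in\B}t_{uv}$.

Let $\B$ be exceptional. A split with ports of sizes $y$ and $z$ has a top of
size $y+z-2$, and costs at most $f(y+z-4)-f(y-2)-f(z-2)$. These terms telescope,
so the splits of $\T(u,\B)$ cost at most $f(w_\B)-\sum_{v\in\B}f(t_{uv})$,
whatever the order of the cuts. Also $t_{uv}\ge n_{uv}-2$, since parallel edges
are distinct split components. So $w_\B$ exceeds $\sum_{v\in\B}t_{uv}$ by at
most twice the number of neighbors of $u$ in $\B$.

Let $\nu_u$ be the number of neighbors of $u$ in exceptional blocks. Adding up,
\[
 E_u\le f\Big(\sum_\B w_\B\Big)-\sum_v f(t_{uv})\le h(t_u)+2L\nu_u .
\]
By planarity, an exceptional block $\B$ contributes at most $6V_\B$ to
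$\sum_u\nu_u$. So the left side of~\eqref{eq:goal} is at most
$12L\sum_{\B\text{ exceptional}}V_\B$. Since $K=48L$, \eqref{eq:goal} follows
from~\eqref{eq:phi}. \qed

\section{Proof of Lemma~\ref{le:flatten}}\label{ap:flatten}

We first analyze one exchange. We then show how to perform it locally, and
finally how to skip the exchanges that make no progress. A \emph{slide} is an
exchange of two binary splits with exactly one shared element. An exchange is
\emph{ordinary} if it is neither a swap nor a slide.

\subsection{The Effect of One Exchange}

Let $\rho$ be rising and $\rho'$ falling, with main ports $a$ and $b$ and at
least one shared element. The \emph{bundle} of a side port is the set of its
elements that lie in the main port of the other rule. The shared elements are
the edges of a bipartite graph on the side ports. Its isolated vertices are
parts, which reappear unchanged in the new partition rules.

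Let $\Gamma$ be any other component of this graph. Suppose that it has $s$ edges
and $V\le s+1$ vertices, of which $j\le2$ are ports of splits. Suppose that in
$M(\rho,\rho')$ it has $x$ edges to $a$ and $y$ edges to $b$, inner edges
included. Its contribution to the new stretch is as follows.
\begin{itemize}
\item If $x,y>0$, its edges at $a$ and $b$ lie in the block of $\infty$. It
yields falling splits of total loss $x-1$ and rising splits of total loss $y-1$.
\item If $y=0<x$, then $\rho'$ is a partition rule, and $\Gamma$ yields one part
of size $x$ of the new falling partition rule. The case $x=0<y$ is symmetric.
\item If $x=y=0$, it yields nothing.
\end{itemize}

The falling loss due to $\Gamma$ was $s+x-j$. It drops by $s+1-j$ if $x,y>0$,
and by $s-j$ otherwise. In the latter case $j\le1$, and $j=1$ forces $s\ge2$.
The rising loss behaves in the same way. Hence
\begin{equation}\label{eq:loss}
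 \text{both losses drop by at least $s/2$, unless $j=2$ and $s=1$,}
\end{equation}
in which case they are unchanged.

The side port of a new split is a rigid node or the bond node for an old side
port. Variables off the stretch lie below old side ports or below new parts, and
only splits are placed below new parts. This proves
statements~\ref{fl:on} and~\ref{fl:off} and the first half of
statement~\ref{fl:mass}.

Let $\lambda$ be the sum of $|B|-2$ over the splits of the stretch, plus the
total size of its non-singleton side parts. Initially
$\lambda\le\min(\ell,\chi)$. Call $\Gamma$ \emph{plain} if it consists of two
singleton parts, or of the ports of two binary splits, or of the port of a
binary split, a singleton part, and at most one other part.

\begin{lemma}\label{le:lambda}
The contribution of $\Gamma$ to $\lambda$ does not increase. If $\Gamma$ is not
plain, it drops by at least $s/3$.
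\end{lemma}

\begin{proof}
Write $\lambda=\lambda_0+\lambda_1$, where $\lambda_1$ is the number of
non-singleton side parts. A new non-singleton part contains an element of the
bundle of an old part, which was not a singleton either. So $\lambda_1$ does not
increase.

In $\lambda_0$, a part counts its degree in $M$ minus one, and the side port of
a split counts its degree minus three. So $\Gamma$ contributes $2s+x+y-V-2j$
before the exchange. Afterwards it contributes $x-1$ if $y=0<x$, and at most
$(x-2)_++(y-2)_+$ if $x,y>0$. Let $\varepsilon$ be the decrease of $\lambda_0$.
\begin{itemize}
\item If $x=y=0$, then $j=0$ and $\varepsilon=2s-V\ge s-1$. It is zero only for
two singletons.
\item If $y=0<x$, or symmetrically, then $\varepsilon=2s+1-V-2j\ge s-2j$, with
$j\le1$, and $s\ge2$ if $j=1$. It is zero only for a binary split and two parts.
If neither part is a singleton, $\lambda_1$ drops.
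\item If $x,y>0$ and $j\le1$, then
$\varepsilon\ge s-1-2j+\min(x,2)+\min(y,2)\ge s-1$. It is zero only if
$j=s=x=y=1$, that is, for a binary split and a singleton.
\item If $j=2$ and $s\ge2$, then $V=2$ and
$\varepsilon\ge2s-6+\min(x,2)+\min(y,2)\ge s-2$. It is zero only if $s=2$ and
$x=y=1$, that is, for two binary splits.
\item If $j=2$ and $s=1$, then $x,y\ge2$, and we are in Case~1 of
Appendix~\ref{ap:cost}. The contribution goes from $(x-2)+(y-2)$ to
$(x-3)_++(y-3)_+$. It drops unless both splits are binary.
\end{itemize}
Thus, unless $\Gamma$ is plain, $\lambda$ drops by at least
$\max(1,s-2)\ge s/3$. \qed
\end{proof}

By~\eqref{eq:loss} and Lemma~\ref{le:lambda},
\begin{equation}\label{eq:total}
 \text{the ordinary exchanges have $O(\ell)$ shared elements in total.}
\end{equation}

\subsection{Performing an Ordinary Exchange}

Before flattening, we insert behind each side port of size at least four a track
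without rules, called its \emph{log}. One end of the log takes over the pipe of
the port, and the other end is piped to the port. This costs $O(\lambda)$ time
and mass. We also give each side part $S$ a value $\omega(S)$, equal to $|S|$ if
$|S|\ge2$ and to $0$ otherwise. A new part receives the sum of the values of the
parts in its component $\Gamma$ that belong to the rule it replaces. Each of
these parts loses a shared element, and at most one inner edge is added. Hence a
non-singleton part always has size at most $\omega$.

Suppose that the shared elements are known. We form a reduced graph from
$M(\rho,\rho')$ by omitting the parts without shared elements, keeping at most
three edges of each bundle, and keeping one edge between $a$ and $b$. Its size
is linear in the number of shared elements, and we apply Lemma~\ref{le:spqr} to
it. To recover the unfolding of $M$, we would only have to put the omitted edges
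back into their bond nodes and the omitted parts back into the partition rules.
We reuse the objects that represent the old partition rules, so the omitted
parts are not touched.

Consider a side port $u$ whose bundle has at least three edges. Below $u$, we
let the main ports be those containing the bundle. By (C), the rules leading
from $u$ to the bond node of the bundle are at most one partition rule, followed
by the splits that cut the tree edges at that node. We append them to the log of
$u$, without touching the bundle. Their side ports are unfolded explicitly, in
time and mass linear in the number of other edges at $u$. Side ports with
smaller bundles are unfolded explicitly altogether, and the ends of their logs
are joined to the result.

The bond node at the end of the log of $u$ is matched with a node in a tree of
$a$ or $b$. If this tree belongs to the block of $\infty$, that node is the side
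port of a new split, which inherits the bundle and the log.

Otherwise the tree belongs to a new part $U$, which may contain several bundles.
We select the bundle of the old part with the greatest value $\omega$. If it has
at least three edges, we first cut the tree edges at its bond node, append these
splits in reverse order to its log, and let $U$ inherit the bundle and the log.
The rest of the tree, including the other bundles, is treated explicitly. Every
new side port of size at least four that inherits no log has been listed
explicitly, and receives a fresh log.

For a component $\Gamma$, all this takes $O(s)$ time and adds $O(s)$ mass, plus
the sizes of the unselected bundles. If $\Gamma$ is plain, it adds no mass off
the stretch. Indeed, all its ports have size at most three, except possibly one
part, which passes to the new rule with one element renamed.

An unselected bundle has size at most the value $\omega$ of its part, and this
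value at least doubles in the merge. Parts merge only with parts descending from
the same rule. For a rule whose non-singleton side parts initially have sizes
$s_1,\dots,s_q$, the unselected bundles therefore cost at most
\[
 \sum_i s_i\log\frac{s_1+\dots+s_q}{s_i}=h(s_1,\dots,s_q)
\]
in total. Together with Lemma~\ref{le:lambda}, this bounds the added mass by
$O(\chi)$ and completes statement~\ref{fl:mass}. By~\eqref{eq:total}, the time
is $O(\ell+\chi)$. The logs and the values $\omega$ can be kept from one
flattening to the next, and $\lambda$ never increases. This gives
statement~\ref{fl:again}.

\subsection{Skipping the Swaps}

We keep the rules of the stretch in a list that supports insertion, deletion,
and comparison of positions in constant time~\cite{ds}. The words \emph{earlier}
and \emph{later} refer to this list. The \emph{source} of a strand is the rising
rule of the stretch at which it begins, if there is one. The \emph{current} rule
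is the falling rule at the first peak.

The current rule is swapped backwards until it meets the latest source of a
strand that it removes. If there is no such source, it passes all rising rules
and is \emph{finished}. Swaps change no strand, so we can jump to that place
directly. The rules created by an exchange are inserted at the position of the
rising rule. They do not affect the earlier rising rules.

When a rule that is not a binary split becomes current, we put the strands that
it removes into a heap, keyed by their sources. Extracting the entries with the
latest key gives the next rising rule and the shared elements. After the
exchange we hand the heap to the \emph{successor} of the current rule, if there
is one. For a partition rule, this is the new falling partition rule. For a
split, it is the split that inherits the bundle. In both cases the successor is
the first new falling rule. For a split this holds because the only other node
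that can be cut off at $a$ is a rigid node above the bond node of the bundle. At
most one strand, the inner edge of the rising rule, has to be inserted into the
heap. Entries that no longer belong to the current rule are discarded when they
are extracted.

All other falling rules build their heaps from scratch. Those created from a
split have total size linear in the number of shared elements. Those created
from a partition rule have total loss at most the difference between its loss
and that of its successor. By~\eqref{eq:total} there are $O(\ell)$ heap
operations.

\subsection{Skipping the Slides}

Within a variable of the stretch, say that one element \emph{precedes} another
if it does so in the linear order obtained by cutting at $\infty$. Let the
current rule be a binary split that replaces strands $x,y$ by $z$, and let the
Boolean $q$ say that $x$ precedes $y$.

Suppose that it slides past a rising binary split $g$ that replaces $x'$ by $w$
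and $x$. The graph of this exchange is $K_4$ with parallel edges between $a$ and
$b$. Afterwards the current rule replaces $x',y$ by a strand $z'$, and $g$, at
its old position, replaces $z'$ by $w$ and $z$. The equations say that each of
the statements ``$w$ precedes $x$'', ``$x'$ precedes $y$'', and ``$w$ precedes
$z$'' is equivalent to $q$. A slide on the side of $y$ is symmetric.

The \emph{ancestors} of a strand are its source and, if the source is a binary
split, the ancestors of the strand entering it. Let $\tau$ be the position of
the latest rule that is a common ancestor of $x$ and $y$, or is an ancestor of
one of them and is not a binary split. Put $\tau=-\infty$ if there is no such
rule. The current rule slides past exactly the ancestors of $x$ and $y$ that are
later than $\tau$. These slides have two effects. First, if $q$ holds, all
branches leaving the path to $x$ must precede that path, and all branches
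leaving the path to $y$ must follow that path; if $q$ fails, the reverse is
required. Second, the two paths are merged, in order of position, into a single
path leading to $z$. We perform all these slides at once.

\paragraph{Groups.}
We partition the rising binary splits into \emph{groups}. A group is connected
by strands, so it forms a binary tree, and the equations recorded so far tie all
its Booleans together. Its outgoing strands therefore have two possible orders,
each the reverse of the other. We store a group as a list
\[
 w_0,\;g_1,\;w_1,\;\dots,\;g_k,\;w_k,
\]
where the $w_i$ are the outgoing strands and $g_i$ is the lowest common ancestor
of $w_{i-1}$ and $w_i$. We also store the entering strand and a literal saying
that the strands appear in this order. The internal strands are not stored. The
list and the positions determine the tree, because every rule is earlier than
its descendants. A new rising binary split forms a group by itself.

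Each list is kept in a balanced search tree that supports splitting,
concatenation, and reversal, and records the earliest rule in each subtree. In
logarithmic time we can then find the group of a strand, its source (the later
of its neighbors in the list), and the earliest rule of any sublist. We can also
\emph{detach}, as a new group, the maximal sublist around a given entry whose
rules are all later than a given position. Such a sublist is a subtree of the
group. Before an ordinary exchange with a rule of a group, at most three
detachments turn that rule into a group by itself.

\paragraph{Performing the slides.}
For a strand $w$ leaving a group, let $t(w)$ be the position of the root of that
group. For any other strand, let $t(w)$ be the position of its source, or
$-\infty$ if it has none. We build two lists $L_x$ and $L_y$, both initially
empty.

To \emph{absorb} the group of $x$, check that $x$ is at an end of its list. If
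it is not, two of its ancestors have branches on opposite sides. The equations
of the slides are then contradictory, and we reject. Otherwise orient the list
so that $x$ is last, and equate its literal with $q$. Delete $x$, put the rest
in front of $L_x$, and replace $x$ by the strand entering the group. Absorbing
the group of $y$ is symmetric, with $y$ first and the rest appended to $L_y$.

As long as $x$ and $y$ do not leave the same group, and the one with the larger
value of $t$ leaves some group, we absorb that group. Such a group lies entirely
after $\tau$. To see this, say that $t(x)>t(y)$. Every non-binary ancestor of
$x$ or $y$ is earlier than $t(x)$. A common ancestor cannot lie in the group of
$x$, for then $y$ would leave this group or one with a later root. So every
common ancestor is earlier than $t(x)$ too.

When the loop stops, $\tau$ is known. If $x$ and $y$ leave the same group, it is
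the position of the earliest rule between them in the list. Otherwise it is
$\max(t(x),t(y))$. We detach the sublists around $x$ and $y$ whose rules are
later than $\tau$, and absorb them if they contain a rule.

If anything was absorbed, the list $L_x,z,L_y$ becomes a new group with literal
$q$, entered by the new output strand of the current rule. This list is the
in-order traversal of the tree that the individual slides would produce. All
rules have kept their positions, so it represents exactly that tree. The current
rule now takes part in an ordinary exchange at position $\tau$, or it is
finished.

\paragraph{Running time.}
Each execution of this procedure ends with an ordinary exchange or with a
finished rule. By~\eqref{eq:total} there are $O(\ell)$ executions. Each creates
$O(1)$ groups, and the ordinary exchanges create $O(\ell)$ groups in total. Each
absorption destroys a group. Hence there are $O(\ell)$ list operations, each
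taking $O(\log(\ell+2))$ time.

When no peak is left, or when we stop after an ordinary exchange, we restore the
internal strands of the groups from their lists within the same time bound. The
total time is $O(\ell\log(\ell+2)+\chi)$. \qed

\end{document}
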